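\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{df}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}

\newenvironment{dem}{\begin{trivlist}\item[]{\sc Proof.}~}{\hfill$\blacksquare$\end{trivlist}}
\newenvironment{rque}[1]{\begin{trivlist}\item[]{\sc #1.}~}{\hfill$\square$\end{trivlist}}

\newcommand{\red}{\mathrm{red}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cst}{$C^*$-\relax}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\bt}{\boxtimes}
\newcommand{\act}{\triangleleft}
\newcommand{\mean}[1]{\langle #1\rangle}

\title{The Baum-Connes conjecture for exact $K$-amenable discrete quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that the Baum-Connes assembly map with coefficients is injective for every exact
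  discrete quantum group, and bijective if the quantum group is also $K$-amenable. It is
  bijective as well for every discrete quantum group with the Haagerup property, in particular
  for every amenable one. We assume neither unimodularity, nor torsion-freeness, nor any central
  approximation property. The Dirac-dual Dirac construction is replaced by a law of large numbers
  in braided tensor powers.
\end{abstract}

This paper proves the Baum-Connes conjecture with coefficients for all exact $K$-amenable discrete
quantum groups and for all discrete quantum groups with the Haagerup property. It also proves the
injectivity half of the conjecture for all exact discrete quantum groups. The precise statement is
Theorem~\ref{thm:main}.

After the work of Cuntz \cite{Cuntz} and of Julg and Valette \cite{JV}, Vergnioux \cite{Ver}
brought $K$-amenability to quantum groups and established it for amalgamated free products of
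amenable discrete quantum groups. As he recalls, the classical model of his cycle is a $\gamma$
element. For groups, $K$-amenability usually comes with a proof of the Baum-Connes conjecture, and
two general theorems are available. The conjecture holds under the Haagerup property, by Higson
and Kasparov \cite{HK}, see also \cite{Tu}. The assembly map is injective for exact groups, and
more generally for coarsely embeddable ones, by Higson \cite{Higson} and by Skandalis, Tu and Yu
\cite{STY}. Counterexamples to injectivity for general groups have recently been announced
\cite{OAI}.

For discrete quantum groups the conjecture was formulated by Meyer and Nest \cite{MN1,MN2,Meyer},
and by Arano and Skalski \cite{AS} in the presence of torsion. It has been verified family by
family: duals of connected compact groups \cite{MN2}, the dual of $SU_q(2)$ and the free quantum
groups \cite{Voigt1,VV}, quantum automorphism groups \cite{Voigt2}, some free wreath products
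\cite{FM}, and the dual of $SU_q(3)$ with trivial coefficients \cite{VY}. We know of no quantum
version of the two general theorems in the literature, even for amenable quantum groups. Their
proofs use Clifford algebras and algebras of functions on an affine Hilbert space, on which a
quantum group does not act.

We use instead a large number of copies of one Fredholm cycle. Means over the copies become
braided commutative in the limit, and proper actions appear there. Observables at infinity and
fluctuation operators come from quantum statistical mechanics \cite{Stormer,GVV}; see \cite{GK}
for a braided de Finetti theorem. Lemma~\ref{lem:local} was suggested by the selection rules for
string order in spin chains \cite{PG}. The convexity argument of Lemma~\ref{lem:convex}, which
frees us from centrality assumptions, is a non-commutative form of Higson's use of probability
measures in \cite{Higson}. The Higson-Kasparov theorem itself is not used.

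\bigskip

The first section fixes the framework of braided tensor products and recalls the definition of the
assembly map. In the second section we study the simplest proper actions of a discrete quantum
group, and prove a slice theorem for braided commutative algebras.

The third section is the analytic core. From an almost invariant Fredholm cycle we build an almost
invariant and invertible operator on a long braided product. In the last section we construct the
cycle from exactness or from the Haagerup property, and obtain the main theorem by computing an
index in two ways.

\section{Braided products and the assembly map}

Let $\Gamma$ be a countable discrete quantum group and $G$ its compact dual. We denote by $S$ and
$S_\red$ the full and reduced Woronowicz \Cst algebras, and by $(\mathcal
S,\delta,\kappa,\varepsilon)$ their dense Hopf $*$-algebra. Corepresentations $u\in M_n(\mathcal
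S)$ are unitary. ``Almost all $u$'' means all irreducible ones but finitely many. \Cst algebras
need not be separable. General references for this section are \cite{BS,DC,NV}.

A \emph{$\Gamma$-algebra} is a \Cst algebra $A$ which is a right $\mathcal S$-module $*$-algebra.
Each corepresentation then gives a non-degenerate $*$-homomorphism
\[
  \alpha_u : A\to M_n(A), \qquad \alpha_u(a)=(a\act u_{ij})_{ij}.
\]
A unital representation $\pi:S\to M(A)$ defines the \emph{inner} action
$\alpha_u(a)=\pi(u)^*(1\otimes a)\pi(u)$, where $\pi(u)$ stands for $(\id\otimes\pi)(u)$.

A \emph{$G$-algebra} is a \Cst algebra $B$ with a continuous coaction $\delta:B\to B\otimes S$
such that $(\id\otimes\varepsilon)\delta=\id$. A \emph{$u$-row} is a row $\mathbf
b=(b_1,\dots,b_n)$ with $\delta(b_j)=\sum_i b_i\otimes u_{ij}$. The entries of all rows span a
dense $*$-subalgebra, the \emph{core}. We always give $G$-algebras the maximal \Cst norm of their
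core, and we write $B_\red$ for the reduced completion. On $M_n(B)$ we use the coaction
$\delta_u(w)=u_{13}(\id\otimes\delta)(w)u_{13}^*$.

A \emph{YD-algebra} (Yetter-Drinfeld algebra) has both structures, and each $\alpha_u$ intertwines
$\delta$ and $\delta_u$. For such algebras the words invariant and equivariant, used alone, refer
to both structures. An invariant ideal has an approximate unit of $G$-invariant elements, and
suitable convex combinations of these are asymptotically $\Gamma$-invariant.

\bigskip

Let $A$ be a $\Gamma$-algebra and $B$ a $G$-algebra. The \emph{braided product} $A\bt B$ is the
maximal \Cst completion of the algebraic tensor product of $A$ with the core of $B$, for the
commutation rule
\begin{equation} \label{eq:braid}
  a\,\mathbf b=\mathbf b\,\alpha_u(a) \qquad (a\in A,\ \mathbf b\text{ a $u$-row of }B).
\end{equation}
For instance $A\bt S$ is the full crossed product. We will constantly use the following
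consequence of~(\ref{eq:braid}): \emph{$G$-invariant elements commute with the factors on their
left, and $\Gamma$-invariant elements commute with the factors on their right.}

The diagonal action makes $A\bt B$ a $\Gamma$-algebra if $B$ is a YD-algebra, and the diagonal
coaction makes it a $G$-algebra if $A$ is a YD-algebra. The product is associative and exact in
each variable, and it preserves full corners given by invariant projections. We write $A^n$ for
braided powers. Equivariant unital completely positive (u.c.p.) maps induce u.c.p.\ maps between
maximal completions and between braided products. Indeed, for such a map $\Phi$ and a $u$-row
$\mathbf b$, the positive matrix $(\Phi(b_i^*b_j))$ is $\delta_u$-invariant, so its square root
has entries in the core.

The reduced product $A\bt_\red B$ is the image of $A\bt B$ in $B_\red\otimes(A\rtimes_\red\Gamma)$
under $ab\mapsto(1\otimes a)\delta(b)$, so that $\CC\bt_\red B=B_\red$. We write $K(A;B)$ for
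either $K_*(A\bt B)$ or $K_*(A\bt_\red B)$, and statements with this symbol hold for both choices.
In each variable this functor is invariant under equivariant homotopy and Morita equivalence, and
has long exact sequences for extensions with an equivariant completely positive section. By the
universal property of $KK^G$ \cite{NV}, $K(A;\,\cdot\,)$ is a homological functor on $KK^G$ which
commutes with direct sums.

Gradings will always be implemented by invariant symmetries. In products of graded algebras we
insert the usual sign in~(\ref{eq:braid}). This does not change a finite product up to
isomorphism. We write $\{a,b\}=ab+ba$ and $|a|^2=a^*a$.

For a unital YD-algebra $V$, let $U(V)$ be the universal \Cst algebra generated by a u.c.p.\ map
$j:V\to U(V)$ \cite{KW}. By universality it is a YD-algebra and $j$ is equivariant. The
$*$-homomorphism extending a u.c.p.\ map on $V$ has the same equivariance properties as that map.

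\begin{lem} \label{lem:markov}
  Let $u\in M_n(\mathcal S)$ be a corepresentation. There is a faithful state $\tau_u$ on $M_n$
  such that, for every YD-algebra $A$:
  \begin{enumerate}
  \item the completely positive map $P_u=(\tau_u\otimes\id)\alpha_u$ preserves $A^G$;
  \item for $a=a^*\in A$, the element $\mathcal E_u(a)=P_u(a^2)-P_u(a)^2+(P_u(a)-a)^2$ satisfies
    \[
      \mathcal E_u(a)\geq0 \quad\text{and}\quad
      \|\mathcal E_u(a)\|\leq\|\alpha_u(a)-1\otimes a\|^2\leq c_u\|\mathcal E_u(a)\|,
    \]
    where $c_u$ depends only on $u$.
  \end{enumerate}
\end{lem}

\begin{dem}
  Since $(u_{ij}^*)$ is similar to a unitary corepresentation, there is a positive invertible
  matrix $\varrho$ of trace $1$ with $\sum_{ij}\varrho_{ij}u_{ki}^*u_{lj}=\varrho_{kl}$. Put
  $\tau_u(m)=\sum\varrho_{ij}m_{ij}$. If $a\in A^G$ then $\delta(a\act u_{ij})=\sum_{kl}(a\act
  u_{kl})\otimes u_{ki}^*u_{lj}$, which gives the first point. The second one follows from the
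  identity $\mathcal E_u(a)=(\tau_u\otimes\id)\big((\alpha_u(a)-1\otimes a)^2\big)$ and the
  faithfulness of $\tau_u$.
\end{dem}

A YD-algebra $R$ is \emph{braided commutative} if~(\ref{eq:braid}) holds for $a$ and $\mathbf b$
in $R$. The multiplication $m:R\bt R\to R$ is then an equivariant $*$-homomorphism, and $R^G$ is
central.

\begin{lem} \label{lem:comm}
  Let $R$ be braided commutative and let $C$ be a YD-algebra.
  \begin{enumerate}
  \item The $G$-invariant elements of $R\bt C$, and the $\Gamma$-invariant elements of $C\bt R$,
    commute with $R$. The same holds for multipliers.
  \item The $\delta_u$-invariant elements of $M_n(R)$ commute with $\alpha_u(R)$.
  \end{enumerate}
\end{lem}

\begin{dem}
  1. In $R\bt C$, relation~(\ref{eq:braid}) holds for $a\in R$ and for rows of either factor,
  hence for all rows. In $C\bt R$ it holds for rows of $R$ and for $a$ in either factor, hence for
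  all $a$.

  2. If $\delta(w_{ij})=\sum w_{kl}\otimes u_{ki}^*u_{lj}$, then
  \[
    \textstyle\sum_i(a\act u_{hi})\,w_{ij}=\sum_{ikl}w_{kl}\,(a\act u_{hi}u_{ki}^*u_{lj})
    =\sum_l w_{hl}\,(a\act u_{lj}),
  \]
  that is, $\alpha_u(a)w=w\alpha_u(a)$.
\end{dem}

\begin{df}
  A $\Gamma$-algebra $X$ is \emph{elementary} if $X\bt S$ is isomorphic to a \Cst algebra of
  compact operators. A $G$-algebra $B$ is \emph{weakly contractible} if $K(X;B)=0$ for every
  elementary $X$.
\end{df}

An elementary algebra is itself an algebra of compact operators. For a projection $e\in X$, the
corner $T=e(X\bt S)e$ is finite-dimensional, and it carries the dual left coaction of $S$. The
corresponding corner of the algebraic product of $X$ and $B$ is the cotensor product of $B$ and
$T$, which is closed in $B_\red\otimes T$. Hence $X\bt B=X\bt_\red B$, and the definition is
unambiguous.

Let us now recall the assembly map. By Baaj-Skandalis duality \cite{BS}, the functor $A\mapsto
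A\rtimes_\red\Gamma$ identifies the Kasparov categories $KK^\Gamma$ and $KK^G$ of separable
algebras. Let $\mathcal P\subset KK^G$ be the localizing subcategory generated by the algebras
$T\otimes C$, with $T$ finite-dimensional and $G$ acting trivially on $C$. Let $\mathcal N$ be its
right orthogonal. We use two results of Arano and Skalski \cite{AS}.
\begin{itemize} \setlength{\itemsep}{0ex}
\item[--] Every $B$ fits in an exact triangle $\Sigma N\to P\to B\to N$ with $P\in\mathcal P$ and
  $N\in\mathcal N$.
\item[--] If $N\in\mathcal N$ and $T$ is finite-dimensional with a left coaction, the two-sided
  crossed product $N\rtimes G\ltimes T$ is $KK$-contractible.
\end{itemize}
The \emph{assembly map} with coefficients in $A$ is the map $K_*(P_\red)\to K_*(B_\red)$, where
$B_\red=A\rtimes_\red\Gamma$.

In our notation the two-sided crossed product is $(G\ltimes T)\bt N$. By duality, an elementary
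$X$ is equivariantly Morita equivalent to $G\ltimes(X\bt S)$, which is an increasing union of
algebras $G\ltimes T$. Therefore \emph{the objects of $\mathcal N$ are weakly contractible}.

\section{Complements on proper actions}

We begin with rigidity properties of finite-dimensional $G$-algebras. The third one is an
equivariant form of a theorem of Johnson \cite{Johnson}. Below, ``small enough'' depends only on
$T$ and on a bound for the norms of the maps.

\begin{lem} \label{lem:finite}
  Let $T$ be a finite-dimensional $G$-algebra and $B$ a unital $G$-algebra.
  \begin{enumerate}
  \item If $T\subset B$ unitally, there is an equivariant conditional expectation $B\to T$.
  \item Let $\theta,\theta':T\to B$ be equivariant algebra homomorphisms such that $\theta(T)$
    commutes with $B^G$. If $\|\theta-\theta'\|$ is small enough, then $\theta=\theta'$.
  \item Let $\sigma:T\to B$ be unital, linear and equivariant. If
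    $d(s,t)=\sigma(st)-\sigma(s)\sigma(t)$ is small enough, there is a unital equivariant algebra
    homomorphism $T\to B$ equal to $\sigma$ modulo the closed ideal generated by the values of
    $d$.
  \end{enumerate}
\end{lem}

\begin{dem}
  Let $\varphi$ be a faithful invariant state on $T$, and $m^*$ the adjoint of the multiplication
  for the associated scalar product. It is an equivariant $T$-bimodule map, and $mm^*$ is
  invertible. Hence $m^*(mm^*)^{-1}(1)=\sum a_i\otimes b_i$ is invariant, $\sum a_ib_i=1$, and
  $\sum ta_i\otimes b_i=\sum a_i\otimes b_it$ for all $t\in T$. We take the $b_i$ linearly
  independent.

  1. Extend $\varphi$ to an invariant state on $B$. The map $b\mapsto\sum
  a_i\varphi(b_ibb_k^*)a_k^*$ is completely positive, equivariant and $T$-bimodular. Its value at
  $1$ is central, invariant and invertible, and we divide by it.

  2. The idempotents $\theta(1)$ and $\theta'(1)$ commute and are close, so they are equal. The
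  invariant element $w=\sum\theta(a_i)\theta'(b_i)$ is invertible in the corresponding corner, and
  $w\theta(t)=\theta(t)w=w\theta'(t)$.

  3. The map $c(t)=\sum\sigma(a_i)d(b_i,t)$ is equivariant and vanishes at $1$. From the identity
  $d(b,st)=d(bs,t)-\sigma(b)d(s,t)+d(b,s)\sigma(t)$ we get
  \[
    c(st)=\sigma(s)c(t)+c(s)\sigma(t)-d(s,t)+O(\|d\|^2).
  \]
  So the defect of $\sigma+c$ is $O(\|d\|^2)$, and the iteration of this correction converges.
\end{dem}

\begin{lem} \label{lem:elem}
  Let $X$ be an elementary $\Gamma$-algebra.
  \begin{enumerate}
  \item If $Z$ is an elementary YD-algebra, then $X\bt Z$ is elementary.
  \item Every non-degenerate inclusion $X\subset C$ of $\Gamma$-algebras, resp.\ of YD-algebras,
    admits a $\Gamma$-equivariant, resp.\ an equivariant, conditional expectation.
  \end{enumerate}
\end{lem}

\begin{dem}
  1. Let $e\in X$ and $f\in Z^G$ be projections, and $T=f(Z\bt S)f$. The projections $ef$ form an
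  approximate unit of $X\bt Z\bt S$, with corners spanned by $eXTe$. By~(\ref{eq:braid}), $Te$ is
  contained in a finite sum of spaces $e'T$ with $e'\in e\act\mathcal S$. These $e'$ have finite
  rank because $\alpha_u(e)$ is a projection. So the corners are finite-dimensional.

  2. For a projection $e\in X$, apply Lemma~\ref{lem:finite} to the dual left coaction. This gives
  an equivariant conditional expectation from $e(C\bt S)e$ onto $e(X\bt S)e$. The ranges being
  finite-dimensional, these maps have a pointwise limit point as $e\to1$, which is an equivariant
  conditional expectation $C\bt S\to X\bt S$. It maps the fixed point algebra $C$ onto $X$. It is
  $S$-bimodular, so its restriction to $C$ commutes with the maps $\alpha_u$.

  In the YD case take $e\in X^G$. The left coaction commutes with the diagonal right coaction, and
  we apply Lemma~\ref{lem:finite} to the resulting action of $G^{\mathrm{op}}\times G$.
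\end{dem}

Let $Z$ be elementary and braided commutative. Then $Z^G$ is spanned by its minimal projections
$1_y$, and $Z$ is the direct sum of the finite-dimensional ergodic $G$-algebras $T_y=1_yZ$. The
classical example is $c_0(\Gamma/\Lambda)$ with $\Lambda$ a finite subgroup. We now construct an
algebra $N(Z)$ which differs from $\CC$ by copies of $Z$, and over which the unit class dies after
multiplication by $Z$. Indices denote legs in braided products.

\begin{lem} \label{lem:cone}
  Let $Z$ be elementary and braided commutative.
  \begin{enumerate}
  \item There is an invariant central projection $\Pi\in M(Z\bt Z)$ with $m(\Pi)=1$ and
    $z_1\Pi=z_2\Pi$ for all $z\in Z$.
  \item There is an extension of YD-algebras $0\to L\to N(Z)\to Z\otimes C(\mathbb T)\to0$ with an
    equivariant completely positive section, and an invariant projection $v$, full in $L$, with
    $vLv=\CC v$.
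  \item There is an invariant isometry $g\in M(Z\bt N(Z))$ with $gg^*=1-v$, such that each
    $1_y(g-1)$ lies in the algebraic product of $T_y$ with the core of $N(Z)$.
  \end{enumerate}
\end{lem}

\begin{dem}
  1. By Lemma~\ref{lem:elem}, $Z\bt Z$ is an algebra of compact operators. So the invariant ideal
  $\ker m$ is a direct summand, and we let $1-\Pi$ be its unit.

  2. Write $\Pi_y=(1_y)_1\Pi=(1_y)_2\Pi=\sum_a(e_a)_1(f_a)_2$, where $(e_a)$ is a basis of $T_y$
  and $f_a\in T_y$. Let $\varphi_y$ be the invariant state of $T_y$. The map $z_1t_2\mapsto
  z\varphi_y(t)$ is a faithful $G$-equivariant conditional expectation from $Z\bt T_y$ onto $Z$, so
  it sends $\Pi_y$ to a positive multiple of $1_y$. Rescaling the $\varphi_y$, we get a faithful
  positive $G$-invariant form $\varphi$ on the algebraic sum $Z_c$ of the $T_y$, such that $\sum
  e_a\varphi(f_a)=1_y$. By the first point $\sum e_a\varphi(f_az)=z$ for $z\in T_y$, so $(f_a)$ is
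  a basis too.

  The space $Z_c$ is $\Gamma$-stable, and the invariance of $\Pi$ gives an equality of locally
  finite sums, taken over all $y$ and $a$:
  \[
    \textstyle\sum e_a\otimes(f_a\act s)=\sum(e_a\act\kappa^{-1}(s))\otimes f_a
    \qquad(s\in\mathcal S).
  \]
  Applying $\id\otimes\varphi$ we get $\sum e_a\varphi(f_a\act s)=\varepsilon(s)1$. Hence $\varphi$
  is $\Gamma$-invariant.

  Thus $H=L^2(Z_c,\varphi)$ is an equivariant Hilbert space, on which $Z$ acts by compact
  operators. Let $\mathcal T$ be the Toeplitz algebra, generated by the shift $t$ of $\ell^2\NN$.
  We put $L=K(\CC\oplus H\otimes\ell^2\NN)$ and $N(Z)=L+Z\otimes\mathcal T$, and we let $v$ be the
  projection onto $\CC$. Toeplitz operators provide the section.

  3. For $z\in Z_c$ let $\hat z\in Lv$ be given by the vector $z\otimes\delta_0$. Put
  $\zeta_y=\Pi_y\hat1_y=\sum_a(e_a)_1\hat f_a$. By the choice of $\varphi$ we have
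  $\zeta_y^*\zeta_y=(1_y)_1v$. Moreover $\Pi_yz_1\hat z'=\zeta_y(zz')_1$, so that
  $\zeta_y\zeta_y^*=\Pi_y\otimes(1-tt^*)$. The strict sum $\zeta=\sum\zeta_y$ is invariant because
  $z\mapsto\hat z$ is equivariant. We take $g=1-v+\Pi\otimes(t-1)+\zeta$.
\end{dem}

The next result is a slice theorem. It is the place where the torsion of $\Gamma$ enters.

\begin{prp} \label{prp:slice}
  Let $R$ be unital and braided commutative, with $R^G=C(\Omega)$. Let $p\in C(\Omega)$ be
  positive, with $\|1\otimes p+\alpha_u(p)\|\leq5/4$ for almost all $u$. Then every $x_0\in\Omega$
  with $p(x_0)>5/8$ has an open neighbourhood $O$ such that:
  \begin{enumerate}
  \item $R_O=C_0(O)R$ is an invariant ideal, and the maps $P_u$ preserve $C_c(O)$;
  \item $M(R_O)$ contains a non-degenerate, elementary, braided commutative YD-subalgebra $Z$.
  \end{enumerate}
\end{prp}

\begin{dem}
  For a closed set $K\subset\Omega$ let $R(K)$ be the corresponding quotient $G$-algebra. Let
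  $\Omega_u\subset\Omega\times\Omega$ be the joint spectrum of the commuting algebras $1\otimes
  C(\Omega)$ and $\alpha_u(C(\Omega))$. We regard it as a closed relation. In $R\bt S$ the equality
  $(1\otimes f)\alpha_u(f')=0$ means that $fu_{ij}^*f'=0$ for all $i,j$. Hence $\Omega_{\bar u}$ is
  the inverse relation of $\Omega_u$.

  If $(x,y)\in\Omega_u$ then $p(x)+p(y)\leq\|1\otimes p+\alpha_u(p)\|$. So only finitely many
  irreducible corepresentations relate two points of $\{p>5/8\}$. Let $w\in M_n(\mathcal S)$ be
  their direct sum. The relation $\Omega_w$ is symmetric.

  The fibre $T=R(\{x_0\})$ is ergodic, so its spectral subspaces are finite-dimensional
  \cite{Boca}. Let $f$ be supported in $\{p>5/8\}$, and let $\mathbf b$ be a $u$-row with $u$
  irreducible and not contained in $w$. Then $f^2\mathbf b=\mathbf b\,\alpha_u(f)(1\otimes f)=0$.
  Therefore $T$ is finite-dimensional. The set $\Omega_w(x_0)$ is the spectrum of a representation
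  of $C(\Omega)$ in $M_n(T)$, so it is finite.

  Lift $T$ to $R$ by a unital $G$-equivariant linear map. Its defect is small over a small compact
  neighbourhood $K$ of $x_0$. By Lemma~\ref{lem:finite} we obtain an equivariant homomorphic lift
  $\sigma_0:T\to R(K)$. Shrinking $K$, we can assume that $K\subset\{p>5/8\}$, that
  $K\cap\Omega_w(x_0)=\{x_0\}$, and, by the second point of that lemma, that
  $\sigma_0(t^*)^*=\sigma_0(t)$. Choose a real $f\in C(\Omega)$, supported in the interior of $K$
  and equal to $1$ near $x_0$, and put $\sigma=f\sigma_0:T\to R$.

  The defect of $\sigma$ is supported in a compact set which misses $\Omega_w(x_0)$. So
  $\alpha_w\sigma$ is multiplicative over a small compact neighbourhood $K_1$ of $x_0$, on which
  $f=1$. Let $\beta:T\to M_n(T)$ be its value at $x_0$. The equivariant homomorphisms
  $\alpha_w\sigma$ and $(\id\otimes\sigma)\beta$ from $T$ to $M_n(R(K_1))$ agree at $x_0$. By
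  Lemmas~\ref{lem:comm} and~\ref{lem:finite}, after shrinking $K_1$ we have
  \begin{equation} \label{eq:slice}
    \alpha_w\sigma=(\id\otimes\sigma)\beta\quad\text{over }K_1.
  \end{equation}

  Choose an open neighbourhood $O_1\subset K$ of $x_0$ with $\Omega_w(O_1)\cap K\subset K_1$. Let
  $O$ be the union of the sets $\{P_uf'>0\}$, over all $u$ and all positive $f'\in C_0(O_1)$. Since
  $\tau_u$ is faithful, $R_O$ is the invariant ideal generated by $C_0(O_1)$, and $O$ is the set of
  points related to $O_1$ by some $\Omega_u$. For $\phi\in C_c(O)$ the support of $P_u\phi$ lies in
  the compact subset $\Omega_{\bar u}(\mathrm{supp}\,\phi)$ of $O$. This proves the first point.

  We have $O\cap K\subset K_1$. So, as multipliers of $R_O$, $f$ is a central projection and
  $\sigma$ is a $*$-homomorphism with $\sigma(1)=f$. Let $Z\subset M(R_O)$ be generated by
  $\sigma(T)\act\mathcal S$. It is a non-degenerate braided commutative YD-subalgebra.
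  By~(\ref{eq:slice}) and the choice of $w$ we have $fZ=\sigma(T)$. Moreover $f\mathcal Sf$ is
  finite-dimensional. So $f$ is a full projection of $Z\bt S$ with a finite-dimensional corner, and
  $Z$ is elementary.
\end{dem}

\section{The mean-field Dirac operator}

\begin{df}
  A \emph{cycle} is a triple $(A,J,F)$, where $A$ is a unital graded YD-algebra, $J$ is an
  invariant ideal, and $F\in A^G$ is an odd self-adjoint contraction whose class modulo $J$ is
  unitary and $\Gamma$-invariant. It is \emph{mixing} if $p=1-F^2$ satisfies $\|1\otimes
  p+\alpha_u(p)\|\leq5/4$ for almost all $u$.
\end{df}

\begin{rque}{Example}
  Let $Z$ be as in Lemma~\ref{lem:cone}. Let $J_Z$ be the corner of $M_2(N(Z))$ defined by
  $1\oplus(1-v)$, with the standard grading, and put
  \[
    F_Z=\begin{pmatrix}0&1-v\\1-v&0\end{pmatrix},\qquad
    k_Z=\begin{pmatrix}0&g^*\\g&0\end{pmatrix}-F_Z.
  \]
  Let $A_Z\subset M(J_Z)$ be generated by $J_Z$, $F_Z$ and the grading. Then $(A_Z,J_Z,F_Z)$ is a
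  cycle, $F_Z$ is invariant and $1-F_Z^2=v\oplus0$. The multiplier $k_Z$ of $Z\bt J_Z$ is
  invariant, and $(F_Z+k_Z)^2=1$.
\end{rque}

In this section we fix a mixing cycle $(A,J,F)$, a corepresentation $u$ and $\epsilon>0$ with
$\|\alpha_u(F)-1\otimes F\|\leq\epsilon$. We abbreviate $P=P_u$ and $\mathcal E=\mathcal E_u$. Let
$V\subset A$ be the sum of $\CC1$ and the even part of $J$. Put $U=U(V)$, with the trivial grading,
and $\bar b=j(b)$ for $b\in V$. Let $U_0\subset U$ be the closed ideal generated by the entries of
all rows $a\mathbf b-\mathbf b\alpha_w(a)$, where $a\in U$ and $\mathbf b$ is a $w$-row of $U$. It
is invariant, and $R=U/U_0$ is braided commutative.

We need two ways of summing over copies. For a unital graded YD-algebra $C$, an even $c\in C$ and
an odd $d\in C^G$, we put in $C^n$
\[
  \mean c=\frac1n\sum_{i=1}^n c_i,\qquad [d]=\frac1{\sqrt n}\sum_{i=1}^n d_i.
\]
We use the same symbols when other factors are inserted between the copies of $C$. Odd
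$G$-invariant elements of distinct factors anticommute, so that
\begin{equation} \label{eq:clifford}
  \{[d],[d']\}=\mean{\{d,d'\}}.
\end{equation}

Here is the law of large numbers. We denote by $C^\ZZ$ the inductive limit of the braided powers
indexed by finite intervals of $\ZZ$.

\begin{lem} \label{lem:lln}
  Let $C$ be a unital graded YD-algebra and $\phi:V\to C$ an even equivariant u.c.p.\ map. For a
  finite interval $I$, let $\rho_I:U\to C^I$ be the $*$-homomorphism extending the mean of the
  maps $\phi_i$, $i\in I$.
  \begin{enumerate}
  \item Let $\omega$ be a shift invariant state on $C^\ZZ$, with GNS vector $\psi$. Then
    $\rho_{[-n,-1]}$ and $\rho_{[1,n]}$ converge strongly to representations $\rho_-$ and $\rho_+$
    of $R$. With the copy of $C$ at $0$ they define a representation of $R\bt C\bt R$, and
    $\rho_-(z)\psi=\rho_+(z)\psi$ for all $z\in R$.
  \item Let $(y_l,c_l)\in U\times C$ be finitely many pairs of even self-adjoint elements, with
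    $\omega(\rho_+(y_l))\leq\omega(c_l)$ for all such $\omega$. For each $\eta>0$ there are $n$ and
    an equivariant u.c.p.\ map $\Phi:U\to C^n$ with $\Phi(y_l)\leq\mean{c_l}+\eta$ for all $l$. It
    takes values in the \Cst algebra generated by the copies of $\phi(V)$.
  \end{enumerate}
\end{lem}

\begin{dem}
  1. Let $b$ be in the core of $V$. By the mean ergodic theorem, both $\rho_{[1,n]}(\bar b)\psi$
  and $\rho_{[-n,-1]}(\bar b)\psi$ converge to the projection of $\phi_0(b)\psi$ on the space $H_0$
  of shift invariant vectors. The same holds for any vector of $H_0$ in place of $\psi$.

  Let $a$ be in the core of a finite power. By~(\ref{eq:braid}), $\phi_i(b)a$ is a finite sum $\sum
  a'\phi_i(b')$, where $a'$ and $b'$ are the same for all $i$ on a given side of $a$. Hence the
  means converge on the vectors $a\psi$. So they converge $*$-strongly, and we obtain
  representations $\rho_\pm$ of $U$.

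  Relation~(\ref{eq:braid}) passes to bounded strong limits. It holds between any finite power and
  $\rho_+$. Taking a second limit, it holds between $\rho_+$ and $\rho_+$, and between $\rho_-$ and
  $\rho_+$. The argument on the left is the same. In particular $\rho_\pm$ vanish on $U_0$. Finally
  $\rho_\pm$ commute with the shift, so they preserve $H_0$. They agree there on $\bar V$, hence on
  $U$.

  2. The functions $\omega\mapsto\max_l\big(\omega(\rho_{[1,n]}(y_l))-\omega(c_l)\big)_+$ are
  continuous and uniformly bounded on the compact space of shift invariant states, and tend to $0$
  pointwise. By the theorems of Lebesgue and Mazur, some convex combination $\Phi_0$ of the maps
  $\rho_{[1,n]}$ satisfies $\omega(\Phi_0(y_l)-c_l)\leq\eta/2$ for all $\omega$ and $l$. Let $\Phi$
  be the mean of those translates of $\Phi_0$ which land in $C^n$. If the conclusion failed for
  infinitely many $n$, the averaged translates of states witnessing this would have a shift
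  invariant limit point, contradicting the choice of $\Phi_0$.
\end{dem}

We now apply Proposition~\ref{prp:slice} to $R$ and $\bar p$. We cover the compact set $\{\bar
p\geq3/4\}$ by the interiors of finitely many compact sets, each one contained in a slice
$(O_i,Z_i)$. We write $(A_i,J_i,F_i)$ and $k_i$ for the data attached to $Z_i$ in the example
above, and we let $E$ be the braided product of the $A_i$. Choose $\phi_i\in C_c(O_i,[0,1])$, equal
to $1$ on the $i$-th compact set, with $\sum\|k_i\|\,\|\alpha_u(\phi_i)-1\otimes\phi_i\|\leq
\epsilon$. Put
\[
  h=\textstyle\sum_i(F_i+\phi_ik_i)\in(R\bt E)^G.
\]
The terms of this sum anticommute. Indeed $F_i$ and $k_i$ are invariant, so they commute in the
graded sense with the factors on their right, and all terms commute with $R$ by
Lemma~\ref{lem:comm}. The square of the $i$-th term is $1$ over the interior of $\{\phi_i=1\}$.
Hence
\begin{equation} \label{eq:h}
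  h^2\geq4\bar p-3\qquad\text{and}\qquad\mathcal E(h)\leq\epsilon^2.
\end{equation}
We lift $h$ to an odd self-adjoint $\tilde h\in(U\bt E)^G$ such that $\tilde h-\sum F_i$ lies in
the sum of the subalgebras $U\bt J_i$. Let $\mathcal H=\{\tilde h,\,P\tilde h,\,P\tilde h-\tilde
h\}$. The images of these elements in $R\bt E$ are linear combinations of the $F_i$ and of terms
$\phi k_i$ with $\phi\in C_c(O_i)$.

The next lemma is the main estimate. It concerns algebras $R\bt U\bt C\bt E\bt R$. We use the
indices $1$, $2$, $3$ for the factors $R$, $U$, $R$. For $a\in\mathcal H$ we write $a_1$ and $a_2$
for the copies of $a$ built on $E$ and on the factor $1$, resp.\ $2$. It is essential that the
bound~(\ref{eq:local1}) is linear in $\omega(\Delta)$.

\begin{lem} \label{lem:local}
  For every $\eta_0>0$ there is a finite family $(b_l)$ in $V$ with the following property, where
  $\Delta=\sum_l|(\bar b_l)_2-(\bar b_l)_1|^2$. For every $\eta>0$ there is a positive $r\in U_0$
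  such that
  \begin{align}
    |\omega(\{a_2,d\})|&\leq\omega(\Delta+r_2)+\eta, \label{eq:local1}\\
    \omega((a_2-a_1)^2)&\leq\omega(\Delta+r_2)+\eta_0. \label{eq:local2}
  \end{align}
  Here $a\in\mathcal H$, $C$ is any unital graded YD-algebra, $d\in C^G$ is any odd self-adjoint
  contraction, and $\omega$ is any state on $R\bt U\bt C\bt E\bt R$ with $\omega(|z_1-z_3|^2)=0$
  for all $z\in R$.
\end{lem}

\begin{dem}
  It suffices to treat the states which vanish on $(U_0)_2$, with $r=0$, $\eta=0$ and $\eta_0/2$ in
  place of $\eta_0$. Indeed, suppose that we have a counterexample for each $r$ in the directed set
  of positive elements of $U_0$. We can take $(C,d)$ independent of $r$, by passing to the
  YD-algebra generated by the family of all $d$'s, and of the gradings, in the product of the
  $C$'s. The numbers $\omega(r_2)$ are bounded, so a limit point of these states vanishes on
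  $(U_0)_2$, and it contradicts the special case. From now on we replace $U$ by $R$.

  Let $\psi$ be a vector in a representation of $R\bt R$, with $\bar b_1\psi=\bar b_2\psi$ for all
  $b\in V$. Then $z_1\psi=z_2\psi$ for all $z\in R$. This follows by induction on the length of
  monomials: if $\mathbf b$ is a $w$-row of $\bar V$, then
  \[
    z_1\mathbf b_1\psi=z_1\mathbf b_2\psi=\mathbf b_2\,\alpha_w(z)_1\psi
    =\mathbf b_2\,\alpha_w(z)_2\psi=z_2\mathbf b_2\psi.
  \]
  So a state which kills all possible $\Delta$ vanishes on $\ker m\subset R\bt R$ and on
  $(a_2-a_1)^2$. The possible $\Delta$ form a convex cone, and~(\ref{eq:local2}) follows by
  compactness of the state space of $R\bt R\bt E$.

  We turn to~(\ref{eq:local1}). The $F_i$ anticommute with $d$, and we may enlarge $\Delta$. So it
  is enough to consider $a=\phi k$, where $(O,Z)$ is one of the slices, $\phi\in C_c(O)$ and
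  $k=1_yk_Z$. We work in the GNS representation of $\omega$, with cyclic vector $\psi$.
  Representations of invariant ideals are extended to multipliers, by zero outside their essential
  subspaces. Thus we have three representations of $Z$, two operators $k_1$ and $k_2$, and the
  projection $\Pi$ of Lemma~\ref{lem:cone} in the legs $1$ and $2$. Being invariant, $\Pi$ commutes
  with $C$ and $E$, and with $R_1$ and $R_2$ by Lemma~\ref{lem:comm}.

  \emph{The part outside $\Pi$.} Let $\chi$ be the characteristic function of the support of
  $\phi$. The projection $e=(1-\Pi)\chi_2$ commutes with $R_1$, $R_2$, $a_2$ and $d$. Hence
  \[
    |\omega((1-\Pi)\{a_2,d\})|\leq2\|a\|\,\omega(e).
  \]
  Choose $\phi',\phi''\in C_c(O,[0,1])$ with $\phi'\chi=\chi$ and $\phi''\phi'=\phi'$. The element
  $c=\phi'_2(1-\phi''_1\Pi)$ of $R\bt R$ satisfies $m(c)=0$ and $ce=e$. No state of $R\bt R$ equal
  to $1$ on $c$ kills all $\Delta$. By compactness we can choose $\Delta$ at least $1$ in all these
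  states. This choice does not depend on $\omega$. As $e$ commutes with $\Delta$ we get
  $e\leq\Delta$, and it remains to multiply $\Delta$ by $2\|a\|$.

  \emph{The part inside $\Pi$.} We have $\Pi k_2=\Pi k_1$. Therefore $\Pi\{a_2,d\}=\{k_1,d'\}$,
  where $d'=\phi_2\Pi d$. We will show that this has expectation zero, by moving $k_1$ to the other
  side of $d'$.

  Write $k=\sum n\,z$ in $Z\bt J_Z$, a finite sum with $n$ in the core of $J_Z$ and $z\in T_y$. Let
  $k'_y$ be the same sum read in $J_Z\bt Z$. This linear identification of the two algebraic
  products is equivariant. So $k'_y$ is $G$-invariant, and the locally finite sum of the $k'_y$
  over all $y$ is $\Gamma$-invariant. As in Lemma~\ref{lem:comm}, that sum commutes with $Z$. So
  does $k'_y$, because $1_y$ is central in $J_Z\bt Z$.

  The operator $k_3=\sum n\,z_3$ thus commutes with $Z_3$. By $G$-invariance it commutes with $Z_1$
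  and anticommutes with $d'$. In particular it commutes with the projection $e_0$ onto the joint
  kernel of the operators $z_1-z_3$, $z\in Z$. Now $k_1e_0=k_3e_0=e_0k_1e_0$ is self-adjoint, so
  that $e_0k_1=e_0k_3$ as well. Since $e_0\psi=\psi$, we conclude that
  $\omega(\{k_1,d'\})=\omega(\{k_3,d'\})=0$.
\end{dem}

\begin{thm} \label{thm:dirac}
  There is a finite sequence of cycles $(A^{(i)},J^{(i)},F^{(i)})$, each equal to $(A,J,F)$ or to
  some $(A_Z,J_Z,F_Z)$, and an odd self-adjoint element $Q$ of the braided product of the
  $A^{(i)}$, such that:
  \begin{enumerate}
  \item $Q=\sum\lambda_iF^{(i)}+K$, with all $\lambda_i>0$ and $K$ in the \Cst algebra generated by
    the $J^{(i)}$;
  \item $Q^2\geq1/5$ and $\|\alpha_u(Q)-1\otimes Q\|^2\leq2c_u\epsilon^2$.
  \end{enumerate}
\end{thm}

\begin{dem}
  The constants are chosen in the following order. Take a small $\eta_0\leq1$, take $(b_l)$ from
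  Lemma~\ref{lem:local}, and put $q=\sum|\bar b_l|^2\in U$ and $c=\|q\|+4$. Take a large integer
  $L\geq c^2$ and put $\eta=\eta_0/L$. Finally take $r$ from Lemma~\ref{lem:local}.
  By~(\ref{eq:h}) and compactness of the state space, we can enlarge $r$ so that
  \begin{equation} \label{eq:lift}
    \tilde h^2\geq4\bar p-3-r-\eta,\qquad\mathcal E(\tilde h)\leq\epsilon^2+r+\eta.
  \end{equation}

  We will build algebras $B_0,\dots,B_L$ and equivariant u.c.p.\ maps $\Phi_\ell:U\to B_\ell$, with
  values in the \Cst algebra generated by the copies of $V$, such that
  \begin{equation} \label{eq:phi}
    \Phi_\ell(r)\leq\eta,\qquad\Phi_\ell(\bar p)\geq\mean p-(\ell+1)\eta.
  \end{equation}
  Lemma~\ref{lem:lln}, applied to $V\subset A$ and to the pairs $(r,0)$ and $(-\bar p,-p)$,
  provides $B_0=A^n$ and $\Phi_0$.

  \emph{One step.} Suppose $B_{\ell-1}$ and $\Phi_{\ell-1}$ are given. Take $m$ with
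  $2\|a\|m^{-1/2}\leq\eta$ for all $a\in\mathcal H$. Let $\Phi':U\to B_{\ell-1}^m$ be the mean of
  the $m$ copies of $\Phi_{\ell-1}$, and put
  \[
    B'=B_{\ell-1}^m\bt E,\qquad\Lambda_\ell=\Phi'\bt\id:U\bt E\to B'.
  \]
  Let $\omega$ be a shift invariant state on $(B')^\ZZ$, and let $\rho_\pm$ be associated with
  $\Phi'\circ j$. We get a state on $R\bt B'\bt R$. Compose it with $\Phi_{\ell-1}$ placed at the
  $i$-th copy. The result is a state $\omega_i$ on $R\bt U\bt B_{\ell-1}^{m-i}\bt E\bt R$, to which
  Lemma~\ref{lem:local} applies, and $\omega_i(r_2)\leq\eta$. The vector $\rho_\pm(\bar b_l)\psi$
  is an orthogonal projection of $\Phi'(\bar b_l)\psi$. Expanding $\Delta$ we therefore find
  \[
    \frac1m\sum_i\omega_i(\Delta)=\omega(\Phi'(q))-\omega(\rho_+(q))=:\nu(\omega).
  \]

  Let $a\in\mathcal H$ and let $d\in B_{\ell-1}^G$ be an odd self-adjoint contraction. The element
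  $\Lambda_\ell(a)$ is the mean of $m$ terms. The $i$-th one is $G$-invariant, so it anticommutes
  with $d_1,\dots,d_{i-1}$. Its anticommutator with $m^{-1/2}d_i$ has norm at most $\eta$. To the
  contraction $m^{-1/2}(d_{i+1}+\dots+d_m)$ we apply~(\ref{eq:local1}). This yields
  \[
    |\omega(\{\Lambda_\ell(a),[d]\})|\leq\nu(\omega)+3\eta.
  \]
  Next, the map $\id\bt\Lambda_\ell$ sends $(a_2-a_1)^2$ to
  $\Lambda_\ell(a^2)-\Lambda_\ell(a)^2+(\Lambda_\ell(a)-a_1)^2$. So~(\ref{eq:local2}) yields
  \[
    \omega(\Lambda_\ell(a^2)-\Lambda_\ell(a)^2)\leq\nu(\omega)+\eta+\eta_0.
  \]

  These inequalities have the form $\omega(\rho_+(q))\leq\omega(c_l)$. We apply the second point of
  Lemma~\ref{lem:lln} to them, for finitely many $d$ to be specified, and to the pairs $(r,0)$ and
  $(-\bar p,-\Phi'(\bar p))$. We obtain $B_\ell=(B')^n$ and a map $\Phi_\ell$
  satisfying~(\ref{eq:phi}). With $\nu_\ell=\mean{\Phi_{\ell-1}(q)}-\Phi_\ell(q)+4\eta$, and
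  using~(\ref{eq:clifford}), we have in $B_\ell$
  \begin{equation} \label{eq:step}
    \pm\{[\Lambda_\ell(a)],[d]\}\leq\|d\|\,\nu_\ell,\qquad
    0\leq\mean{\Lambda_\ell(a^2)}-[\Lambda_\ell(a)]^2\leq\nu_\ell+\eta_0.
  \end{equation}
  In particular $\nu_\ell\geq0$. These errors telescope: in each $B_\ell$ we have
  \begin{equation} \label{eq:budget}
    \mean{\nu_1}+\dots+\mean{\nu_\ell}\leq c.
  \end{equation}

  \emph{Summing over the steps.} Starting from $\Theta_0=\Psi_0=0$, we define equivariant linear
  maps with values in $B_\ell$ by
  \[
    \Theta_\ell(a)=[\Theta_{\ell-1}(a)]+L^{-1/2}[\Lambda_\ell(a)],\qquad
    \Psi_\ell(b)=\mean{\Psi_{\ell-1}(b)}+L^{-1}\mean{\Lambda_\ell(b)}.
  \]
  The $\Psi_\ell$ are completely positive contractions, and $\Psi_L$ is unital. At step $\ell$ we
  require~(\ref{eq:step}) for the elements $d=\Theta_{\ell-1}(a)$, $a\in\mathcal H$, and for
  $d=[F]$, $[PF]$, $[PF-F]$.

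  Let $M$ be the maximum of the norms $\|\Theta_\ell(a)\|$, for a fixed $a\in\mathcal H$. Expanding
  the squares and using~(\ref{eq:clifford}), (\ref{eq:step}) and~(\ref{eq:budget}), we get
  \[
    \|\Theta_\ell(a)^2-\Psi_\ell(a^2)\|\leq cML^{-1/2}+cL^{-1}+\eta_0.
  \]
  Hence $M^2\leq\|a\|^2+M+2$, so $M$ is bounded independently of $\eta_0$ and $L$. In the same way
  $\|\{\Theta_L(a),[d]\}\|\leq2cL^{-1/2}$ for $d=F$, $PF$, $PF-F$. Thus, for these $d$ and for
  $a\in\mathcal H$,
  \begin{equation} \label{eq:square}
    \big([d]+\tfrac12\Theta_L(a)\big)^2=\mean{d^2}+\tfrac14\Psi_L(a^2)+o(1),
  \end{equation}
  where $o(1)$ is as small as we wish in norm if $\eta_0$ is small and then $L$ is large.

  Put $Q=[F]+\frac12\Theta_L(\tilde h)$. It has the form required in the first point.
  By~(\ref{eq:lift}), (\ref{eq:phi}) and~(\ref{eq:square}),
  \[
    Q^2\geq1-\mean p+\tfrac14(4\mean p-3)-o(1)=\tfrac14-o(1).
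  \]
  All our maps commute with $P$, so~(\ref{eq:square}) also applies to $PQ$ and $PQ-Q$. This gives
  \[
    \mathcal E(Q)=\mean{\mathcal E(F)}+\tfrac14\Psi_L(\mathcal E(\tilde h))+o(1)
    \leq\tfrac54\epsilon^2+o(1).
  \]
  We conclude with Lemma~\ref{lem:markov}.
\end{dem}

\section{Exactness, $K$-amenability and the Baum-Connes conjecture}

Exactness and the Haagerup property will be used through a common consequence. For an ordinary
group it is a reformulation of coarse embeddability into Hilbert space in terms of positive
definite kernels, cf.~\cite{GuK}.

\begin{df} \label{df:coarse}
  We say that $\Gamma$ is \emph{coarsely embeddable} if there are a unital representation
  $\pi_0:S\to L(H_0)$, $H_0\neq0$, and u.c.p.\ maps $\theta_n:S\to L(H_0)$, $n\geq1$, such that:
  \begin{enumerate}
  \item for each $u$, $\|\theta_n(u)-\pi_0(u)\|\to0$ as $n\to\infty$;
  \item for each $n$, $\|\theta_n(u)\|\to0$ as $u$ tends to infinity among irreducible
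    corepresentations.
  \end{enumerate}
\end{df}

\begin{rque}{Example}
  The Haagerup property \cite{DFSW} is exactly the case $\pi_0=\varepsilon$. It holds for all
  amenable $\Gamma$.

  If $\Gamma$ is exact, i.e.\ if $S_\red$ is exact, we take for $\pi_0$ the regular representation
  and argue as Ozawa does for groups \cite{Ozawa}. The inclusion $S_\red\subset L(\ell^2\Gamma)$ is
  a pointwise norm limit of u.c.p.\ maps which factor through compressions to finite sums of
  Peter-Weyl subspaces \cite[Sections 1.6 and 3.9]{BO}. Each such compression vanishes on the
  coefficients of almost all $u$.
\end{rque}

From now on $\Gamma$ is coarsely embeddable. Let $\theta_n=t_n^*\pi_n(\cdot)t_n$ be Stinespring
dilations, with isometries $t_n:H_0\to H_n$, and let $\pi=\bigoplus_{n\geq0}\pi_n$. The algebra
$C=L(\bigoplus H_n)\otimes_{\max}S$ is a YD-algebra for the coaction $\id\otimes\delta$ and the
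inner action defined by $(\pi\otimes\id)\delta$. The projections $e_n\in C$ onto the $H_n$ are
invariant. We put
\[
  Y_0=e_0Ce_0,\qquad Y=U(Y_0).
\]
For $n\geq1$ let $E_n$ be the equivariant Hilbert $Y$-module obtained from $e_nCe_0\otimes Y$ with
the inner product $\langle c\otimes y,c'\otimes y'\rangle=y^*j(c^*c')y'$. Let $I$ be the YD-algebra
of compact operators on $Y\oplus\bigoplus E_n$. The projection $v\in I$ onto $Y$ is invariant and
full, and $vIv=Y$.

The vectors $t_n\otimes1\in E_n$ define $G$-invariant partial isometries $\xi_n\in I$, with
$\xi_n^*\xi_n=v$ and
\begin{equation} \label{eq:xi}
  (1\otimes\xi_n^*)\,\alpha_u(\xi_n)=(\id\otimes j)
  \big(u_{13}^*\,\theta_n(u)_{12}^*\,\pi_0(u)_{12}\,u_{13}\big).
\end{equation}
In particular $\|\alpha_u(\xi_n)-1\otimes\xi_n\|\to0$ as $n\to\infty$. Define multipliers
\[
  f_n=1+\sum_{i\geq n}(\xi_i\xi_{i+1}^*-\xi_i\xi_i^*)\in M(I),\qquad
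  F_n=\begin{pmatrix}0&f_n^*\\f_n&0\end{pmatrix}.
\]
Then $1-F_n^2=\xi_n\xi_n^*\oplus0$, and the $F_n$ agree modulo $J=M_2(I)$. The $E_i$ are invariant
and orthogonal, so $\alpha_u(F_n)-1\otimes F_n$ has entries in $J$ and tends to $0$ in norm. Let
$A$ be generated by $J$, the $F_n$ and the grading. Each $(A,J,F_n)$ is a cycle. It is mixing
by~(\ref{eq:xi}), because $\|p+p'\|\leq1+\|pp'\|$ for projections $p$, $p'$.

We call \emph{word} a finite braided product whose letters are $Y$ and algebras $N(Z)$. The units
of the letters $Y$ and the projections $v$ of the letters $N(Z)$ define an equivariant homomorphism
$\CC\to W$ for each word $W$.

\begin{prp} \label{prp:kill}
  For every $G$-algebra $B$ and every $x\in K(\CC;B)$, there is a word $W$ such that $x$ is mapped
  to $0$ in $K(W;B)$.
\end{prp}

\begin{dem}
  By suspension we can assume that $x$ has degree $0$. By split exactness it is enough to kill $x$
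  after adjoining a unit to $B$. Write $x=[e]-[e']$, with $e'$ a scalar projection. We can take for
  $e$ the spectral projection of $(1/2,\infty)$ of a self-adjoint matrix over the core of $B^+$,
  whose spectrum avoids $1/2$. By~(\ref{eq:braid}) and the Cauchy formula there are a
  corepresentation $u$ and a constant $c$ such that
  \begin{equation} \label{eq:commutator}
    \|ae-ea\|\leq c\,\|\alpha_u(a)-1\otimes a\|
  \end{equation}
  for every element $a$ of every $\Gamma$-algebra.

  Choose $\epsilon$ with $2c^2c_u\epsilon^2<1/5$, and apply Theorem~\ref{thm:dirac} to $(A,J,F_n)$
  with $n$ large. We work in matrices over the product, full or reduced, of the $A^{(i)}$ and
  $B^+$. Let $\mathcal J_i$ be the ideal generated by $J^{(i)}$, and $\mathcal J=\bigcap\mathcal
  J_i$. Then $\mathcal J$ comes from the product of the $J^{(i)}$ and $B^+$. Passing to a full
  corner, we have $K_*(\mathcal J)=K(W;B^+)$ for a word $W$. The image of $[e]$ there is
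  $[e\mathbf v]$, where $\mathbf v$ is the product of all the projections $v\oplus0$.

  Let $K'$ be any odd self-adjoint element of the \Cst algebra generated by the $J^{(i)}$, and
  $Q'=\sum\lambda_iF^{(i)}+K'$. Modulo $\mathcal J_i$, the element $F^{(i)}$ is an invariant
  symmetry, and $K'$ only involves the other factors. So $F^{(i)}$ commutes with $e$ and
  anticommutes with $Q'-\lambda_iF^{(i)}$ in that quotient, and there $(eQ'e)^2\geq\lambda_i^2e$.
  Hence $eQ'e$ is invertible modulo $\mathcal J$. Its graded index in $K_0(\mathcal J)$ does not
  depend on $K'$, since these operators form an affine space. We compute it for two choices.

  First take $Q'=Q$. By~(\ref{eq:commutator}) we have $\|Qe-eQ\|^2<1/5$, and
  \[
    (eQe)^2=eQ^2e-eQ(1-e)Qe\geq\big(\tfrac15-\|Qe-eQ\|^2\big)\,e.
  \]
  So $eQe$ is invertible and the index is $0$.

  Next let $Q'$ be obtained from $\sum\lambda_iF^{(i)}$ by replacing each copy of $F_n$ by
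  $F_{n'}$. Its terms anticommute, so its non-zero spectrum is bounded below in absolute value by
  $\min\lambda_i$. Its kernel projection is $\xi\xi^*$, where $\xi$ is the product of the elements
  $\xi_{n'}\oplus0$ of the factors $A$ and $v\oplus0$ of the factors $A_Z$. This projection lies
  under the positive part of the grading, and $\xi^*\xi=\mathbf v$. As $n'\to\infty$, the
  commutators of $e$ with $Q'$ and with $\xi$ tend to $0$, while the $\lambda_i$ do not change. So
  for large $n'$ the index is $[e\mathbf v]$.

  Thus $[e\mathbf v]=0$. The same argument applies to $e'$, with the same $W$.
\end{dem}

It remains to remove the letters of $W$. This is why we passed from $Y_0$ to $Y$: its
representations depend on convex data.

\begin{lem} \label{lem:convex}
  Let $T$ be a finite-dimensional $G$-algebra, $X$ an elementary $\Gamma$-algebra and $Z$ an
  elementary YD-algebra. The inclusions
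  \[
    T\to Y\bt T,\qquad X\to X\bt Y,\qquad Z\to Y\bt Z
  \]
  are homotopy equivalences of $G$-algebras, $\Gamma$-algebras and YD-algebras respectively.
\end{lem}

\begin{dem}
  By Lemma~\ref{lem:elem} there is a $\Gamma$-equivariant conditional expectation $X\bt Y_0\to X$.
  It induces a $\Gamma$-equivariant u.c.p.\ map $j':Y_0\to M(X)$. By bimodularity we have
  $a\,j'(\mathbf b)=j'(\mathbf b)\,\alpha_u(a)$ for $a\in X$ and $u$-rows $\mathbf b$ of $Y_0$.
  This relation is linear in $j'$, so it holds for the u.c.p.\ maps $(1-t)j+tj':Y_0\to M(X\bt Y)$.
  These extend to $*$-homomorphisms on $Y$ which satisfy~(\ref{eq:braid}). We obtain a path of
  $\Gamma$-equivariant endomorphisms of $X\bt Y$, fixing $X$, from the identity to a retraction
  onto $X$.

  The other two cases are proved in the same way, with the expectations $Y_0\bt T\to T$ and
  $Y_0\bt Z\to Z$ of Lemmas~\ref{lem:finite} and~\ref{lem:elem}.
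\end{dem}

\begin{prp} \label{prp:vanish}
  If $B$ is weakly contractible, every $x\in K(\CC;B)$ is mapped to $0$ in $K(Y^M;B)$ for some $M$.
\end{prp}

\begin{dem}
  Let us also allow elementary braided commutative algebras $Z$ as letters. We claim that
  $K(W;B)=0$ as soon as $W$ contains such a letter.

  Suppose first that $W$ has no letter $N(Z)$. By Lemma~\ref{lem:convex} we can remove, up to
  homotopy, the letters $Y$ to the left of the first $Z$. By Lemmas~\ref{lem:convex}
  and~\ref{lem:elem} we can then absorb the remaining letters from left to right. So $W$ is
  $\Gamma$-homotopy equivalent to an elementary algebra, and the claim holds. The general case
  follows by induction on the number of letters $N(Z)$, using the extension of
  Lemma~\ref{lem:cone} and the Morita equivalence between $L$ and $\CC$.

  The same extension now shows that inserting a letter $N(Z)$ in a word, by means of $v$, induces
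  an isomorphism on $K(\,\cdot\,;B)$. Hence the word $W$ of Proposition~\ref{prp:kill} satisfies
  $K(W;B)\simeq K(Y^M;B)$, compatibly with the maps from $K(\CC;B)$.
\end{dem}

\begin{thm} \label{thm:main}
  Let $\Gamma$ be a countable discrete quantum group.
  \begin{enumerate}
  \item If $\Gamma$ is exact, or more generally coarsely embeddable, the Baum-Connes assembly map
    is injective for all separable coefficients.
  \item If $\Gamma$ has the Haagerup property, for instance if it is amenable, the assembly map is
    bijective for all separable coefficients.
  \item The same conclusion holds if $\Gamma$ is $K$-amenable and exact, or more generally
    $K$-amenable and coarsely embeddable.
  \end{enumerate}
  In the last two cases $K_*(B_\red)=0$ for every separable weakly contractible $G$-algebra $B$.
\end{thm}

\begin{dem}
  1. We use reduced products. By Lemma~\ref{lem:convex}, the natural map $K(\CC;P)\to K(Y^M;P)$ is
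  bijective for the generators $P=T\otimes C$ of $\mathcal P$. Hence it is bijective for all
  $P\in\mathcal P$. Consider the triangle $\Sigma N\to P\to B\to N$. An element of the kernel of
  the assembly map is the boundary $\partial x$ of some $x\in K(\CC;N)$. By
  Proposition~\ref{prp:vanish}, $x$ dies in some $K(Y^M;N)$. So $\partial x$ dies in $K(Y^M;P)$,
  and $\partial x=0$.

  For the other two points it suffices to prove the last assertion, since $N$ is weakly
  contractible.

  2. We can take $\pi_0=\varepsilon$. Then $Y_0=S$ with its inner action, and $\varepsilon$ extends
  to a $\Gamma$-equivariant character of $Y$. Applying it repeatedly to the leftmost factor, we get
  a $\Gamma$-equivariant character of $Y^M$. So $K(\CC;B)\to K(Y^M;B)$ is injective, and
  Proposition~\ref{prp:vanish} gives $K(\CC;B)=0$.

  3. We use full products, and we show that $K_*(B)\to K_*(Y\bt B)$ is injective for every
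  $G$-algebra $B$. By $K$-amenability, the class $[\varepsilon]\in KK(S,\CC)$ comes from
  $KK(S_\red,\CC)$ \cite[Theorem 1.4]{Ver}. We represent it by unital representations $\pi_\pm$ of
  $S_\red$ on spaces $H_\pm$, and by an operator $H_+\to H_-$ which is a unitary intertwiner modulo
  compact operators. We give $L(H_\pm)$ the inner actions. The operator identifies the two Calkin
  algebras with one $\Gamma$-algebra $\mathcal Q$.

  Extend $\pi_\pm$ to u.c.p.\ maps on $Y_0\rtimes_\red\Gamma$ by Arveson's theorem. The extensions
  are $S_\red$-bimodular, so they restrict to $\Gamma$-equivariant maps $Y_0\to L(H_\pm)$. Their
  images in $\mathcal Q$ are joined by a segment. We thus get a $\Gamma$-equivariant unital
  $*$-homomorphism from $Y$ to
  \[
    D=\{(a_+,f,a_-)\in L(H_+)\oplus C([0,1],\mathcal Q)\oplus L(H_-)
    ~|~f(0)=\dot a_+,\ f(1)=\dot a_-\}.
  \]
  Let $D_0\subset D$ be the subalgebra where $f$ is constant. By exactness of $\bt$ and the five
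  lemma, $K_*(D_0\bt B)\to K_*(D\bt B)$ is bijective.

  The algebra $D_0\bt B$ acts on $B\otimes H_\pm$, with $B$ acting through
  $(\id\otimes\pi_\pm)\delta$. Our operator makes this a Kasparov $(D_0\bt B,B)$-module. Its
  restriction to $B$ induces $((\id\otimes\varepsilon)\delta)_*=\id$ on $K_*(B)$. So $K_*(B)\to
  K_*(D\bt B)$ is injective, and it factors through $K_*(Y\bt B)$.

  By iteration $K_*(B)\to K_*(Y^M\bt B)$ is injective. If $B$ is weakly contractible,
  Proposition~\ref{prp:vanish} gives $K_*(B)=0$. Finally $B$ is equivariantly Morita equivalent to
  a full crossed product by $\Gamma$. So $K_*(B_\red)=K_*(B)$ by $K$-amenability \cite[Theorem
  1.4]{Ver}.
\end{dem}

\begin{rque}{Example}
  Let $\Gamma$ be an amalgamated free product of two amenable discrete quantum groups. Its reduced
  \Cst algebra is a reduced amalgamated free product \cite[Proposition 2.4]{Ver}, so it is exact
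  \cite{Dykema}. Moreover $\Gamma$ is $K$-amenable \cite[Theorem 3.3]{Ver}. Hence it satisfies the
  Baum-Connes conjecture with coefficients, whatever the amalgamated subgroup and the torsion. By
  the permanence of $K$-amenability proved in \cite{FG}, the same holds for amalgamated free
  products of arbitrary exact $K$-amenable discrete quantum groups.

  The $q$-deformations of compact semisimple Lie groups are coamenable \cite{Banica}. So their
  duals satisfy the conjecture with coefficients, in every rank.

  Finally let $\Gamma$ be as in the second or third point, and let $C$ be separable with
  $K_*(C)=0$. Then $S\otimes_{\max}C$ is weakly contractible, so $K_*(S_\red\otimes C)=0$. This
  means that $S_\red$ satisfies the K\"unneth formula \cite{CEO}. In particular this holds for the
  \Cst algebra of every second countable coamenable compact quantum group.
\end{rque}

\begin{rque}{Remark}
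  Theorem~\ref{thm:main} concerns the assembly map in $K$-theory. We do not prove the strong form
  $\mathcal P=KK^G$ of the conjecture: the splittings used for the last two points are equivariant
  for $\Gamma$ but not for $G$. Nor do we treat $K$-amenable quantum groups which are not coarsely
  embeddable, because Lemma~\ref{lem:convex} relies on the convexity of the conditions in
  Definition~\ref{df:coarse}.
\end{rque}

\begin{thebibliography}{99} \small \setlength{\itemsep}{0ex}

\bibitem{AS} Y.~Arano and A.~Skalski, On the Baum-Connes conjecture for discrete quantum groups
  with torsion and the quantum Rosenberg conjecture, \emph{Proc. Amer. Math. Soc.} 149 (2021),
  arXiv:2008.12453.
\bibitem{BS} S.~Baaj and G.~Skandalis, Unitaires multiplicatifs et dualit\'e pour les produits
  crois\'es de $C^*$-alg\`ebres, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993).
\bibitem{Banica} T.~Banica, Representations of compact quantum groups and subfactors, \emph{J.
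  Reine Angew. Math.} 509 (1999).
\bibitem{Boca} F.~Boca, Ergodic actions of compact matrix pseudogroups on $C^*$-algebras,
  \emph{Ast\'erisque} 232 (1995).
\bibitem{BO} N.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations},
  Amer. Math. Soc., 2008.
\bibitem{CEO} J.~Chabert, S.~Echterhoff and H.~Oyono-Oyono, Going-down functors, the K\"unneth
  formula, and the Baum-Connes conjecture, \emph{Geom. Funct. Anal.} 14 (2004).
\bibitem{Cuntz} J.~Cuntz, $K$-theoretic amenability for discrete groups, \emph{J. Reine Angew.
  Math.} 344 (1983).
\bibitem{DFSW} M.~Daws, P.~Fima, A.~Skalski and S.~White, The Haagerup property for locally compact
  quantum groups, \emph{J. Reine Angew. Math.} 711 (2016).
\bibitem{DC} K.~De Commer, Actions of compact quantum groups, \emph{Banach Center Publ.} 111
  (2017).
\bibitem{Dykema} K.~Dykema, Exactness of reduced amalgamated free product $C^*$-algebras,
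  \emph{Forum Math.} 16 (2004).
\bibitem{FG} P.~Fima and E.~Germain, The $KK$-theory of fundamental $C^*$-algebras, \emph{Trans.
  Amer. Math. Soc.} 370 (2018).
\bibitem{FM} A.~Freslon and R.~Martos, Torsion and $K$-theory for some free wreath products,
  \emph{Int. Math. Res. Not.} (2020).
\bibitem{GVV} D.~Goderis, A.~Verbeure and P.~Vets, Non-commutative central limits, \emph{Probab.
  Theory Related Fields} 82 (1989).
\bibitem{GK} R.~Gohm and C.~K\"ostler, Noncommutative independence from the braid group $\mathbb
  B_\infty$, \emph{Comm. Math. Phys.} 289 (2009).
\bibitem{GuK} E.~Guentner and J.~Kaminker, Exactness and the Novikov conjecture, \emph{Topology} 41
  (2002).
\bibitem{Higson} N.~Higson, Bivariant $K$-theory and the Novikov conjecture, \emph{Geom. Funct.
  Anal.} 10 (2000).
\bibitem{HK} N.~Higson and G.~Kasparov, $E$-theory and $KK$-theory for groups which act properly
  and isometrically on Hilbert space, \emph{Invent. Math.} 144 (2001).
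\bibitem{Johnson} B.~E.~Johnson, Approximately multiplicative maps between Banach algebras,
  \emph{J. London Math. Soc.} 37 (1988).
\bibitem{JV} P.~Julg and A.~Valette, $K$-theoretic amenability for $SL_2(\mathbb Q_p)$, and the
  action on the associated tree, \emph{J. Funct. Anal.} 58 (1984).
\bibitem{KW} E.~Kirchberg and S.~Wassermann, $C^*$-algebras generated by operator systems, \emph{J.
  Funct. Anal.} 155 (1998).
\bibitem{Meyer} R.~Meyer, Homological algebra in bivariant $K$-theory and other triangulated
  categories II, \emph{Tbil. Math. J.} 1 (2008).
\bibitem{MN1} R.~Meyer and R.~Nest, The Baum-Connes conjecture via localisation of categories,
  \emph{Topology} 45 (2006).
\bibitem{MN2} R.~Meyer and R.~Nest, An analogue of the Baum-Connes isomorphism for coactions of
  compact groups, \emph{Math. Scand.} 100 (2007).
\bibitem{NV} R.~Nest and C.~Voigt, Equivariant Poincar\'e duality for quantum group actions,
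  \emph{J. Funct. Anal.} 258 (2010).
\bibitem{OAI} OpenAI, A torsion-free counterexample to reduced Baum-Connes injectivity, preprint,
  2026, github.com/openai/math.
\bibitem{Ozawa} N.~Ozawa, Amenable actions and exactness for discrete groups, \emph{C. R. Acad.
  Sci. Paris} 330 (2000).
\bibitem{PG} D.~P\'erez-Garc\'{\i}a, M.~Wolf, M.~Sanz, F.~Verstraete and J.~I.~Cirac, String order
  and symmetries in quantum spin lattices, \emph{Phys. Rev. Lett.} 100 (2008).
\bibitem{STY} G.~Skandalis, J.-L.~Tu and G.~Yu, The coarse Baum-Connes conjecture and groupoids,
  \emph{Topology} 41 (2002).
\bibitem{Stormer} E.~St{\o}rmer, Symmetric states of infinite tensor products of $C^*$-algebras,
  \emph{J. Funct. Anal.} 3 (1969).
\bibitem{Tu} J.-L.~Tu, La conjecture de Baum-Connes pour les feuilletages moyennables,
  \emph{$K$-Theory} 17 (1999).
\bibitem{Ver} R.~Vergnioux, $K$-amenability for amalgamated free products of amenable discrete
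  quantum groups, \emph{J. Funct. Anal.} 212 (2004).
\bibitem{VV} R.~Vergnioux and C.~Voigt, The $K$-theory of free quantum groups, \emph{Math. Ann.}
  357 (2013).
\bibitem{Voigt1} C.~Voigt, The Baum-Connes conjecture for free orthogonal quantum groups,
  \emph{Adv. Math.} 227 (2011).
\bibitem{Voigt2} C.~Voigt, On the structure of quantum automorphism groups, \emph{J. Reine Angew.
  Math.} 732 (2017).
\bibitem{VY} C.~Voigt and R.~Yuncken, Equivariant Fredholm modules for the full quantum flag
  manifold of $SU_q(3)$, \emph{Doc. Math.} 20 (2015).

\end{thebibliography}

\end{document}
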